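# Scattering for three-dimensional anharmonic crystals with three-phonon resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Newton's equations for an unpinned three-dimensional lattice with vector displacements and a general anharmonic energy. The harmonic part is either that of the simple cubic crystal with nearest-neighbour forces or that of discrete isotropic elasticity. We prove that small localized perturbations of the equilibrium decay and scatter to free phonons. No null condition is imposed on the quadratic forces, and the three-phonon resonances may be degenerate along curves.

## 1 Introduction

Our subject is the lattice system

$$\partial_t^2q=-D^*W'(Dq),\qquad (q,\partial_tq)|_{t=0}=(q_0,q_1)\tag{1.1}$$

on $\mathbb Z^3$. Here $q(t,x)\in\mathbb R^3$ is the displacement, $(Dq)_{ij}(x)=q_i(x+e_j)-q_i(x)$ is the strain, and $D^*$ is the adjoint of $D$. The energy $W$ is smooth near $0$, and $W=W_2+W_3$ with $W_3(A)=O(|A|^3)$. We consider two harmonic parts:

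- **(A)** $W_2(A)=\frac12\sum_{i,j}K_{ij}A_{ij}^2$, where $K_{ii}=K_\parallel>0$ and $K_{ij}=K_\perp>0$ for $i\ne j$.
- **(B)** $W_2(A)=\frac\mu2|A|^2+\frac{\lambda+\mu}2(\operatorname{tr}A)^2$, where $\mu>0$, $\lambda+\mu>0$ and $\lambda\neq0$.

Case (A) contains the Fermi–Pasta–Ulam crystal, in which atoms at $\ell x+q(t,x)$ interact with their six neighbours through a pair potential $V$. There $K_\parallel=V''(\ell)$ and $K_\perp=V'(\ell)/\ell$. These numbers are positive exactly when all phonons of nonzero wave number have positive frequency. Case (B) is the finite-difference version of isotropic elasticity, and it includes all Lamé constants $\lambda,\mu>0$.

We ask whether the equilibrium $q=0$ is asymptotically stable. Two neighbouring problems have a negative answer. One-dimensional chains with quadratic forces carry solitary waves of arbitrarily small energy [8]. In the three-dimensional continuum, small elastic waves can form singularities [14], and global existence is known under a null condition [1, 21].

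The positive results for lattices concern nonlinearities of higher order. Mielke and Patz [16] proved dispersive stability of chains with nonlinearity of degree greater than four. Schultz [19] found the decay rate $t^{-7/6}$ for the scalar wave equation on $\mathbb Z^3$; see [3, 5, 22] for related linear estimates. Wang [24] obtained small data scattering on $\mathbb Z^3$ for the scalar nonlinearity $|u|^{p-1}u$ with $p\ge71/21$. For the chain with quadratic forces, Teschl and Zand [23] studied global existence and blow-up. We know of no scattering theorem for a three-dimensional crystal with resonant quadratic forces.

The obstacle is that two phonons can merge into one, a process that goes back to Peierls [18]. If two branches have speeds $v_1>v_2$ along the first axis, their frequencies satisfy

$$\omega_{\rm fast}(2\eta)=2\omega_{\rm slow}(\eta)\qquad\text{for }\eta=(\eta_1,0,0),\quad\cos(\eta_1/2)=v_2/v_1 .$$

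So the normal form method [20] does not apply. Such points are also space-time resonances in the sense of [10, 12]. For multispeed Klein–Gordon systems, resonances of this kind were treated by Germain [9], Ionescu and Pausader [13] and Deng [6], whose dispersion relations are radial and massive. In (1.1) there is no rotation invariance, and every frequency has a conical zero. In case (B), moreover, the resonance function has a whole curve of resonant critical points for every admissible $\lambda,\mu$.

We prove that, for small localized data, the solution of (1.1) decays and approaches a harmonic solution in the energy norm.

The proof runs as follows. We cut the force into dyadic time blocks and estimate the space-time Fourier transform of each block, as in Fourier–Lebesgue restriction spaces [11]. Multiplication by a wave then has two bounds. On weighted $L^\infty_\xi$ it loses only logarithms, by an estimate for the two-phonon density of states. On $L^2_\xi$, multiplication by a wave emitted at an early time gains a power, because that wave decays faster than $1/t$. Interpolation gives a gain on $L^p_\xi$ for large $p$. The interaction of two early waves is split into a resonant and a nonstationary part, as in [10, 12]. To estimate the density of states we combine Esseen's smoothing device [7] with the factorization of the lattice Schrödinger propagator into Bessel functions, used in [15, 22].

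Section 2 fixes notation and Section 3 states the theorem. Section 4 introduces the norms, Section 5 contains the linear estimates, and Section 6 proves the theorem. The degenerate resonances are classified in the Appendix.

## 2 Notation

We write $\langle y\rangle=(1+|y|^2)^{1/2}$, and $A\lesssim B$ means $A\le CB$. On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ we put

$$|\xi|^2=\sum_j|e^{i\xi_j}-1|^2,\qquad\Sigma(\xi)=\prod_j|\sin\xi_j|,\qquad\boldsymbol\pi=(\pi,\pi,\pi),$$

and we use the distance $|\xi-\xi'|$. The distance to the empty set is $1$. Let $Z$ be the union of the six circles $\{\xi_i=\xi_j=0\}$ and $\{\xi_i=\xi_j=\pi\}$, $i\neq j$, and let $d(\xi)=\operatorname{dist}(\xi,Z)$.

A hat denotes the Fourier transform in space or in one real variable, and

$$\tilde F(\tau,\xi)=\mathcal FF(\tau,\xi)=\int\sum_xe^{-i(t\tau+x\cdot\xi)}F(t,x)\,dt .$$

The multiplier with symbol $|\xi|$ is $|D|$. We call $m$ a *symbol* if $|\nabla^nm|\le C_n|\xi|^{-n}$ for all $n$. We fix an even $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$. The letters $S,S',T$ range over $1,2,4,\dots$.

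Besides van der Corput's lemma and Marcinkiewicz interpolation, we use the following standard facts.

**Lemma 2.1.**

(i) *The Bessel functions satisfy $|J_0(l)|\lesssim\langle l\rangle^{-1/2}$ and $|J_n(l)|\lesssim|l^2-n^2|^{-1/4}$, uniformly in $n\in\mathbb Z$* [17, Ch. 11].

(ii) *If $P$ is a polynomial of degree $16$ with leading coefficient $A$, then $\{s\in\mathbb R:|P(s)|\le\gamma\}$ is covered by $16$ intervals of length $2(\gamma/|A|)^{1/16}$.*

(iii) *Let $f,g\geq0$ be continuous semialgebraic functions on a compact semialgebraic set, with $f^{-1}(0)\subset g^{-1}(0)$. Then $g^n\lesssim f$ for some $n$. Also, the sets in a semialgebraic family have a bounded number of connected components* [4].

In (iii) the torus is regarded as a subset of $\mathbb C^3$.

## 3 Main Result

Put $\mathcal Lq=D^*W_2'(Dq)$ and

$$\varepsilon=\|\langle x\rangle^3q_0\|_{\ell^2}+\|\langle x\rangle^3q_1\|_{\ell^2}.$$

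For small $\varepsilon$, conservation of energy gives a unique global solution $q\in C^2(\mathbb R;\ell^2)$ of (1.1).

**Theorem 3.1.** *Assume (A) or (B). There are $\varepsilon_0,\alpha,C>0$, depending only on $W$, such that the following statements hold for $\varepsilon\le\varepsilon_0$ and $t\geq0$.*

(i) $\|Dq(t)\|_{\ell^\infty}+\|\partial_tq(t)\|_{\ell^\infty}\le C\varepsilon\langle t\rangle^{-\alpha}$.

(ii) *There is a finite-energy solution $q_+$ of $\partial_t^2q_++\mathcal Lq_+=0$ such that*

$$\|D(q-q_+)(t)\|_{\ell^2}+\|\partial_t(q-q_+)(t)\|_{\ell^2}\le C\varepsilon\langle t\rangle^{-\alpha}.$$

**Remark 3.2.** By time reversal the same holds as $t\to-\infty$. In case (A) no parameter is excluded, so linear stability of the nearest-neighbour simple cubic crystal implies its nonlinear asymptotic stability. In case (B) no null condition is needed, in contrast to the continuum. Our exponent $\alpha$ is small, and we do not claim the linear decay rate.

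## 4 Formulation of the Problem

Let $\zeta=(e^{i\xi_j}-1)_j$. In both cases $\mathcal L$ is the Fourier multiplier $\sum_i\omega_i^2\Pi_i$, where

$$\omega_i(\xi)^2=\sum_jK_{ij}(2-2\cos\xi_j)$$

and the $\Pi_i$ are complementary orthogonal projections whose entries are symbols. In case (A), $\Pi_i=e_ie_i^\top$ for $i=1,2,3$. In case (B), $\Pi_1=\bar\zeta\zeta^\top/|\xi|^2$, $\Pi_2=I-\Pi_1$ and $K_{ij}=v_i^2$, with $v_1^2=\lambda+2\mu$ and $v_2^2=\mu$.

The letters $a,b,c$ denote signed branches. For $c=(\pm,i)$ we set $\omega_c=\pm\omega_i$, $\Pi_c=\Pi_i$, $K_{cj}=K_{ij}$ and $\bar K_c=\sum_jK_{ij}$.

Let $G=W_3'$. For the continuity argument we replace (1.1) by

$$\partial_t^2q+\mathcal Lq=-\phi(t/R)D^*G(Dq),\qquad t\ge0,\quad1\le R\le\infty.\tag{4.1}$$

All constants below are independent of $R$.

**Lemma 4.1.** *There is $\Lambda\ge2$ such that, for small $\varepsilon$, the solution of (4.1) is global and*

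$$\sum_x\big(1+(|x|-\Lambda t)_+\big)^6\big(|\partial_tq|^2+|Dq|^2\big)\lesssim\varepsilon^2 .$$

**Proof.** While $Dq$ is small, the density $\mathcal H=\frac12|\partial_tq|^2+W_2(Dq)+\phi(t/R)W_3(Dq)$ is comparable to $|\partial_tq|^2+|Dq|^2$. The function $\varrho(y)=(1+\log(1+e^y))^6$ satisfies $0<\varrho'(y')\lesssim\varrho'(y)$ for $|y'-y|\le1$. Evaluating it at $|x|-\Lambda t$ and summing by parts, we get

$$\frac d{dt}\sum\varrho\mathcal H\le(C-\Lambda)\sum\varrho'\mathcal H+\frac CR1_{t\le2R}\sum\varrho\mathcal H .$$

Take $\Lambda\ge C$ and apply Gronwall's inequality. ■

Put $\vartheta(t)=(1-\phi(t))1_{t>0}$ and

$$F=(\partial_t^2+\mathcal L)(\vartheta q)=2\vartheta'\partial_tq+\vartheta''q-\vartheta\,\phi(t/R)D^*G(Dq).$$

This force is supported in $t\ge1$. By Lemma 4.1, for $N\geq2\Lambda t$,

$$\|F(t)\|_{\ell^1}\lesssim\varepsilon,\qquad\||x|F(t)\|_{\ell^1}\lesssim\varepsilon t,\qquad\|F(t)\|_{\ell^1(|x|\ge N)}\lesssim\varepsilon N^{-3/2}.\tag{4.2}$$

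Let $\mathcal E_cF(t)=\int_0^te^{i(t-t')\omega_c}F(t')\,dt'$, and define the symbol $m_c$ by $m_cv=(2i\omega_c)^{-1}(\Pi_cv)\zeta^\top$. For $t\geq2$,

$$u:=Dq=\mathcal EF:=\sum_cm_c\mathcal E_cF,\qquad\partial_tq=\frac12\sum_c\Pi_c\mathcal E_cF.\tag{4.3}$$

We next describe the resonances. Given $a,b$, write

$$\eta'=\xi-\eta,\quad s=\omega_a(\eta),\quad s'=\omega_b(\eta'),\quad\Phi=s+s',\quad r_j=K_{bj}/K_{aj},$$

and $z_j=K_{aj}(s'+r_js\,e^{i\xi_j})$. Derivatives of $\Phi$ are always taken in $\eta$. Direct computation gives

$$\operatorname{Im}(e^{-i\eta_j}z_j)=-ss'\,\partial_j\Phi,\qquad\sum_j\operatorname{Re}(e^{-i\eta_j}z_j)=\bar K_as'+\bar K_bs-\tfrac12ss'\Phi.\tag{4.4}$$

Let $\mathcal N_c=\{(\tau,\xi):|\tau-\omega_c(\xi)|\le\delta_0|\xi|\}$, where $\delta_0>0$ is so small that $|\tau|\sim|\xi|$ on $\mathcal N_c$. Let $\mathcal S^c_{ab}$ be the set of $(\xi,\eta)$ such that

- $\xi,\eta,\eta'\neq0$ and $(\Phi,\xi)\in\mathcal N_c$;
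- $\nabla\Phi=0$ and at least two of the $z_j$ vanish.

Let $Z_c$ be the projection of $\bigcup_{a,b}\mathcal S_{ab}^c$ to the variable $\xi$. The Appendix proves the following separation property.

**Lemma 4.2.** *For small $\delta_0$, the sets $\mathcal S^c_{ab}$ are compact and $Z_c\subset Z\setminus\{\boldsymbol\pi\}$. Moreover, $\eta\notin Z_a$ whenever $(\xi,\eta)\in\mathcal S_{ab}^c$.*

Fix such a $\delta_0$ and put $d_c=\operatorname{dist}(\cdot,Z_c)$. With $\kappa_0=10^{-4}$ and a number $\kappa\in(0,\kappa_0]$ to be chosen in Section 5, define

$$w_c(\xi)=|\xi|^{-\kappa_0}d_c(\xi)^{-\kappa}.$$

Let $\mathcal W(\tau,\xi)$ be the minimum of $|\xi|\Sigma(\xi)^{-2/5}$ and of those $w_c(\xi)$ for which $(\tau,\xi)\in\mathcal N_c$. Our norms are

$$[F](\xi)=\sup_\tau\frac{|\tilde F(\tau,\xi)|}{\mathcal W(\tau,\xi)},\qquad\|F\|_{(p)}=\big\|[F]\big\|_{L^p(\mathbb T^3)}.$$

Since $\Sigma\le|\xi|^3$, we have $\mathcal W\gtrsim1$. Hence

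$$\|F\|_{(\infty)}\lesssim\|F\|_{L^1\ell^1},\qquad\|F\|_{(2)}\lesssim\|F\|_{L^1\ell^2}.\tag{4.5}$$

## 5 Estimates for Free Phonons

We begin with integrable decay. For the operator $\mathcal L=-\Delta$, the sharp rate is in [19]. Our dispersion relations are anisotropic, so we give a proof.

**Lemma 5.1.** *Let $\sigma=1/2000$. For every symbol $m$,*

$$\|e^{it\omega_c}mf\|_{\ell^\infty}\lesssim\langle t\rangle^{-1-\sigma}\|f\|_{\ell^1}.$$

**Proof.** We may assume $\omega=\omega_c\ge0$ and $t\geq2$. We write $K_j=K_{cj}$ and estimate the kernel at $x$.

Frequencies with $\omega\le2t^{-2/5}$ contribute $O(t^{-6/5})$. On the remaining frequencies, $m$ agrees with a multiplier whose kernel has $\ell^1$ norm $O(\log t)$, by dyadic decomposition. It therefore suffices to treat the amplitude $\psi_0(\omega)=1-\phi(t^{2/5}\omega)$.

Put $v=-x/t$ and $\gamma=t^{-1/20}$. The product

$$\prod_\pm\big(\tfrac12\omega^2-\bar K_c\pm K_1\cos\xi_1\pm K_2\cos\xi_2\pm K_3\cos\xi_3\big)$$

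over all eight choices of sign vanishes. It is a polynomial in $\omega$ and the quantities $K_j^2\cos^2\xi_j$. Where $|\nabla\omega-v|\le\gamma$, we have $K_j^2\cos^2\xi_j=K_j^2-\omega^2v_j^2+O(\gamma)$. By Lemma 2.1(ii), the values of $\omega$ at such points lie in 16 intervals of length $O(\gamma^{1/16})$.

Write $\psi_0=\psi_1+\psi_2$ on the range of $\omega$. Here $\psi_2$ vanishes on those intervals, while $\psi_1$ has bounded variation and support of measure $O(\gamma^{1/16})$. Both satisfy $|\psi_i^{(n)}|\lesssim t^{2n/5}$. The contribution of $\psi_2$ decays rapidly, since each integration by parts gains $t^{-1}t^{2/5}\gamma^{-2}=t^{-1/2}$.

For $\psi_1$, put $g(y)=e^{it\sqrt y}\psi_1(\sqrt y)$. Fourier inversion in $y=\omega^2$ bounds the kernel by

$$C\int|\hat g(l)|\prod_j|J_{x_j}(2K_jl)|\,dl .$$

For $|l|\le c_0t$ with $c_0$ small, $\hat g(l)$ decays rapidly in $t$ by nonstationary phase. Van der Corput's lemma gives $\|\hat g\|_\infty\lesssim t^{-1/2}$, and Plancherel's theorem gives $\|\hat g\|_2\lesssim\gamma^{1/32}$. Thus $\|\hat g\|_5\lesssim\gamma^{1/80}t^{-3/10}$. By Lemma 2.1(i), each Bessel factor has norm $O(t^{-7/30})$ in $L^{15/4}(|l|\geq c_0t)$. Hölder's inequality gives the bound $\gamma^{1/80}t^{-1}=t^{-1-1/1600}$. ■

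We turn to the two-phonon density of states. Fix $a,b,\tau$, a point $\xi$ with $\Sigma=\Sigma(\xi)\neq0$, and $0<\delta\le1$. Put $L=\log(2/\delta)$ and

$$d\nu=|\xi|\,\delta^{-1}1_{|\Phi-\tau|\le\delta}\,d\eta,\qquad B_\gamma=\{\eta:\min(|\nabla\Phi|,|\eta|,|\eta'|)\le\gamma\}.$$

The setting is symmetric in $(a,\eta)$ and $(b,\eta')$. We may assume that $\tau$ is bounded, since otherwise $\nu=0$.

**Proposition 5.2.** *There are $\kappa,\theta>0$ such that, for $\delta\le\gamma\le1$,*

$$\int\big(w_a(\eta)w_b(\eta')\big)^2d\nu\lesssim L^2\mathcal W(\tau,\xi),\qquad\nu(B_\gamma)\lesssim L^2\gamma^\theta\mathcal W(\tau,\xi).$$

Three lemmas precede the proof. Let $d_{ab}$ be the distance from $\xi$ to the union of those circles $\{\xi_i=\xi_j\in\{0,\pi\}\}$ for which $r_i=r_j$.

**Lemma 5.3.** *For every interval $I$,*

$$\nu(|s|\in I)\lesssim L|I|^{1/2}|\xi|\Sigma^{-1/3}.\tag{5.1}$$

*If $(\tau,\xi)\in\mathcal N_c$, then also*

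$$\nu(|\eta|\le h)\lesssim L^2h\,|\xi-\boldsymbol\pi|^{-1/2},\qquad\nu(|s|\in I)\lesssim L|I|^{1/3}/d_{ab}.\tag{5.2}$$

**Proof.** We may assume $s\geq0$ and $I\subset[0,h]$ with $h\lesssim1$. On the support of $\nu$ we have $s'^2-(\tau-s)^2=O(\delta)$. Majorize this condition by a nonnegative function whose Fourier transform is supported in $[-1/\delta,1/\delta]$. This gives

$$\nu(s\in I)\lesssim|\xi|\int_{|k|\le1/\delta}\Big|\int g_k(s^2)e^{iks'^2}d\eta\Big|\,dk,\qquad g_k(y)=1_I(\sqrt y)e^{-ik(\tau-\sqrt y)^2}.$$

The variables separate in $\int e^{i(ls^2+ks'^2)}d\eta$, whose modulus is

$$(2\pi)^3\prod_j\big|J_0(2K_{aj}|l+kr_je^{i\xi_j}|)\big| .$$

By Parseval's formula,

$$\nu(s\in I)\lesssim|\xi|\int_{|k|\le1/\delta}\int|\hat g_k(l)|\Gamma_k(l)\,dl\,dk,\qquad\Gamma_k(l)=\prod_j\langle l+kr_je^{i\xi_j}\rangle^{-1/2}.$$

The range $|k|\le1$ contributes $O(|\xi||I|)$, which is acceptable. Let $|k|\geq1$. The phase of $g_k$ has second derivative of size $|k\tau|y^{-3/2}$. Therefore

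$$\|\hat g_k\|_2\lesssim|I|^{1/2},\qquad\|\hat g_k\|_\infty\lesssim h^{3/2}|k\tau|^{-1/2},\qquad\|\hat g_k\|_3\lesssim|I|^{1/3}|k\tau|^{-1/6}.$$

Put $l=ky$ and $\varsigma=\min(|\xi|,|\xi-\boldsymbol\pi|)$. The numbers $\rho_j=|y+r_je^{i\xi_j}|$ satisfy

$$\rho_j^2=(|y|-r_j)^2+|y|r_j|e^{i\xi_j}+\operatorname{sgn}y|^2 .$$

Hence the largest of them is $\gtrsim\varsigma\langle y\rangle$, the two largest are $\gtrsim d_{ab}\langle y\rangle$, and each is at least $\big||y|-r_j\big|$. Also $\int\rho_j^{-3}dy\lesssim|\sin\xi_j|^{-2}$. These facts and Hölder's inequality give

$$\|\Gamma_k\|_2\lesssim|k|^{-1}\Sigma^{-1/3},\qquad\|\Gamma_k\|_1\lesssim(|k|\varsigma)^{-1/2}\log(2+|k|),\qquad\|\Gamma_k\|_{3/2}\lesssim|k|^{-5/6}/d_{ab}.$$

Pair the two lists of bounds in order and integrate in $k$. For (5.2), use $|\tau|\sim|\xi|$. ■

**Lemma 5.4.** *Let $\delta\le\gamma\le1$. On $\{|\Phi-\tau|\le\delta,\ |\nabla\Phi|\le\gamma\}$, the values of $|s|$ are covered by $16$ intervals of length $C\gamma^{1/32}/\Sigma$. If $|\tau|\geq\gamma^{1/16}$, length $C\gamma^{1/32}$ suffices.*

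**Proof.** By (4.4), $\operatorname{Re}(e^{-i\eta_j}z_j)=\pm|z_j|+O(\gamma)$, and so

$$\prod_\pm\big(\tfrac12\tau ss'-\bar K_as'-\bar K_bs\pm|z_1|\pm|z_2|\pm|z_3|\big)=O(\gamma).$$

The product is a polynomial in $(s,s')$. Substituting $s'=\tau-s+O(\gamma)$ gives a polynomial in $s$ of degree 16 with leading coefficient $(\tau/2)^8$. Lemma 2.1(ii) settles the case $|\tau|\geq\gamma^{1/16}$.

If $|\tau|<\gamma^{1/16}$, then $s'=-s+O(\gamma^{1/16})$, and (4.4) gives

$$s\operatorname{Im}\big(e^{-i\eta_j}(r_je^{i\xi_j}-1)\big)=O(\gamma^{1/16}).$$

We have $|r_je^{i\xi_j}-1|\gtrsim\Sigma$. So either $|s|\le\gamma^{1/32}$, or $\eta$ lies within $C\gamma^{1/32}/\Sigma$ of one of eight points. ■

By Lemma 2.1(iii), $\Phi$ has a bounded number of monotonicity intervals on each coordinate circle. On a circle in direction $j$ we therefore have

$$\big|\{|\Phi-\tau|\le\delta,\ |\partial_j\Phi|\geq\gamma\}\big|\lesssim\delta/\gamma.\tag{5.3}$$

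The set $\{d(\eta)\le\gamma^2\}$ has volume $O(\gamma^4)$, and its coordinate projections have area $O(\gamma^2)$. Consequently

$$\nu\big(d(\eta)\le\gamma^2,\ |\nabla\Phi|\geq\gamma\big)\lesssim|\xi|\gamma,\qquad\nu\big(d(\eta)\le\gamma^2\big)\lesssim|\xi|\gamma\ \text{ if }\delta\geq\gamma.\tag{5.4}$$

**Lemma 5.5.** *There are $\theta_0,\gamma_0\in(0,10^{-3})$ with the following property. Let $(\tau,\xi)\in\mathcal N_c$, $\delta\le\gamma\le\gamma_0$ and $h=\gamma^{\theta_0}\le|\xi|$. Then*

$$E=\big\{\eta:|\Phi-\tau|\le\delta,\ |\nabla\Phi|\le\gamma,\ |\eta|,|\eta'|\geq h,\ \operatorname{dist}((\xi,\eta),\mathcal S_{ab}^c)\geq h\big\}$$

*satisfies $\nu(E)\lesssim Lh$.*

**Proof.** Put $\rho=\gamma^{1/200}$. We have $|\tau|\geq\gamma^{1/16}$, so Lemma 5.4 places $|s|$ in 16 intervals of length $C\gamma^{1/32}$. If $d_{ab}\geq\rho$, then (5.2) gives $\nu(E)\lesssim L\rho$.

Otherwise we may assume that $r_1=r_2$ and that $e^{i\xi_1},e^{i\xi_2}$ are within $\rho$ of the same number $\pm1$. For $j=1,2$ we then have $z_j=K_{aj}z+O(\rho)$, where $z=s'\pm r_1s$ is real. Apply Lemma 2.1(iii) on $\mathcal N_c\times\mathbb T^3$ to

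$$f=|\Phi-\tau|+\sum_j|\operatorname{Im}(e^{-i\eta_j}z_j)|+|z_1|+|z_2|,\qquad g=|\xi||\eta||\eta'|\operatorname{dist}((\xi,\eta),\mathcal S^c_{ab}).$$

On $E$ this gives $\rho+|z|\gtrsim h^n$, with $n$ independent of $\theta_0$. Choose $\theta_0$ so that $\rho^{1/4}\le h^{2n+4}$. For small $\gamma_0$ we obtain $|z|\gtrsim h^n$.

Now (4.4) gives $|\sin\eta_j|+|\sin\eta_j'|\lesssim\rho^{1/2}$ for $j=1,2$. Thus $s^2-K_{a3}(2-2\cos\eta_3)$ is within $C\rho$ of one of four constants. The restriction on $s$ confines $\eta_3$ to boundedly many arcs of length $C\rho^{1/2}$. Hence $E$ is covered by boundedly many cubes of side $C\rho^{1/2}$ centred in $E$.

The Hessian of $\Phi$ is

$$\partial_i\partial_j\Phi=\delta_{ij}\frac{\operatorname{Re}(e^{-i\eta_j}z_j)}{ss'}-\frac{K_{ai}K_{aj}\sin\eta_i\sin\eta_j}{s^3}-\frac{K_{bi}K_{bj}\sin\eta'_i\sin\eta'_j}{s'^3}.$$

On each cube, its $(1,2)$ block differs by $O(\rho^{1/2}h^{-3})$ from a constant diagonal matrix with entries of modulus $\gtrsim h^n$. So, in a slice $\eta_3=\text{const}$, the set where $|(\partial_1\Phi,\partial_2\Phi)|\le y$ has diameter $O(yh^{-n})$.

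By (5.3), each dyadic value $y\geq\sqrt\delta$ of this gradient contributes area $O(\delta h^{-n})$ to $\{|\Phi-\tau|\le\delta\}$. The values below $\sqrt\delta$ contribute $O(\delta h^{-2n})$. Integrating in $\eta_3$, we get $\nu(E)\lesssim L\rho^{1/2}h^{-2n}\le Lh$. ■

**Proof of Proposition 5.2.** We compare with each of the weights whose minimum is $\mathcal W$.

*The weight $|\xi|\Sigma^{-2/5}$.* By (5.1) and Lemma 5.4,

$$\nu(B_\gamma)\lesssim L|\xi|\Sigma^{-1/3}\min(1,\gamma^{1/32}/\Sigma)^{1/2}\le L\gamma^{1/480}|\xi|\Sigma^{-2/5}.$$

By (5.4), the same bound holds for $\nu(d(\eta)\le\gamma^2)$ and all $\gamma\le1$. Since $8\kappa_0<1/960$, it follows that

$$\int d(\eta)^{-8\kappa_0}d\nu\lesssim L|\xi|\Sigma^{-2/5}.$$

This suffices, because $w_a,w_b\lesssim d^{-2\kappa_0}$.

*The weight $w_c$, for $(\tau,\xi)\in\mathcal N_c$.* We first claim that

$$\nu(|\eta|\le h)\lesssim L^2h\qquad\text{for all }h>0.\tag{5.5}$$

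For $\xi$ away from $\boldsymbol\pi$ this is (5.2). For $\xi$ near $\boldsymbol\pi$, we have $|\nabla\Phi|\gtrsim1$ when $\eta$ or $\eta'$ is small, because $\nabla\omega_i(\boldsymbol\pi)=0$. Hence (5.3) proves (5.5) for small $h$. Moreover $d_c(\xi)\gtrsim1$ by Lemma 4.2. So (5.3) and Lemma 5.5, with a fixed small $\gamma$, give $\nu(\mathbb T^3)\lesssim L$. (When $\delta$ exceeds that $\gamma$, the bound is trivial.) This proves (5.5), and in particular $\nu(\mathbb T^3)\lesssim L^2$.

Let $\gamma$ be small and $h=\gamma^{\theta_0}$. If $\min(|\xi|,d_c(\xi))\geq h$, then (5.5) and Lemma 5.5 give $\nu(B_\gamma)\lesssim L^2h$. Otherwise $h^\kappa w_c(\xi)\gtrsim1$. In both cases

$$\nu(B_\gamma)\lesssim L^2\gamma^{\theta_0\kappa}w_c(\xi).$$

By Lemma 4.2, the condition $d_a(\eta)\le\gamma^2$ forces $(\xi,\eta)$ to stay a fixed distance from $\mathcal S^c_{ab}$. Therefore (5.4), (5.5) and Lemma 5.5 give $\nu(d_a(\eta)\le\gamma^2)\lesssim L^2h$ when $|\xi|\geq h$. Using the total mass when $|\xi|<h$, we find for every $\xi$ that

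$$\nu(d_a(\eta)\le\gamma^2)\lesssim L^2(\gamma^{\theta_0}/|\xi|)^{\kappa_0}.$$

Choose $\kappa=\theta_0\kappa_0/20$. Then

$$\int d_a(\eta)^{-8\kappa}d\nu\lesssim L^2|\xi|^{-\kappa_0},\qquad\int|\eta|^{-8\kappa_0}d\nu\lesssim L^2,$$

the second bound coming from (5.5). The same bounds hold for $(b,\eta')$. The arithmetic–geometric mean inequality gives the first assertion, and the second holds with $\theta=\theta_0\kappa$. ■

## 6 Proof of Theorem 3.1

Put $\chi(t)=(\phi(t)-\phi(2t))1_{t>0}$ and $F_T=\chi(t/T)F$, so that $F=\sum_TF_T$. Set $\beta=\sigma/40$, and fix an integer $p>210/(\beta\theta)$. For $R<\infty$ let

$$X=\sup_TT^{20/p}\|F_T\|_{(p)},\qquad Y=X+\varepsilon .$$

**Proposition 6.1.** *If $Y\le1$, then $X\le C\varepsilon+CY^2$.*

We first pass from $L^p$ to $L^\infty$.

**Lemma 6.2.** $\|F_S\|_{(\infty)}\lesssim YS^{-11/p}$.

**Proof.** The function $[F_S]$ is the maximum of

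$$\frac{\Sigma^{2/5}}{|\xi|}\sup_\tau|\tilde F_S(\tau,\xi)|\qquad\text{and}\qquad\frac1{w_c}\sup_{|y|\le\delta_0}|\tilde F_S(\omega_c(\xi)+y|\xi|,\xi)| .$$

By (4.2), the suprema have Lipschitz constants $O(\varepsilon S^2)$. The factors in front of them are bounded.

Let $\rho=S^{-3}$. The points $\xi'$ with $|\xi'-\xi|\le\rho$ and $\min_j|\sin\xi_j'|\geq\rho/100$ form a set of measure $\gtrsim\rho^3$. At such a point, each of $|\cdot|$, $d_c$ and $\Sigma$ is at least a constant times its value at $\xi$. The same is true of $\Sigma^{2/5}/|\cdot|$. Indeed, $|\xi'|\lesssim|\xi|$ if $|\xi|\geq\rho$, and otherwise $\rho^{1/5}$ separates the two values up to constants.

Thus $[F_S](\xi)\lesssim[F_S](\xi')+\varepsilon S^2\rho$. Averaging over $\xi'$ gives $[F_S](\xi)\lesssim S^{9/p}\|F_S\|_{(p)}+\varepsilon/S$. ■

From now on $T\geq8$ and $L=\log T$. We write $\psi_T=\psi(t/T)$, where $\psi$ lies in a bounded set of smooth functions supported in $[1/2,2]$. Let $\mathcal E^T$ be $\mathcal E$ with its kernel multiplied by $\phi((t-t')/2T)$. For forces supported in $t\geq0$, the two operators agree on $t\le2T$. Define

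$$\mathcal M_\varrho(\tau,\xi)=\sum_c\frac{w_c(\xi)^\varrho}{|\tau-\omega_c(\xi)|+1/T}+\frac{\Sigma(\xi)^{-2\varrho/5}}{\langle\tau\rangle}.$$

For $\varrho\le6/5$, all the numerators belong to $L^2(\mathbb T^3)$.

**Lemma 6.3.**

(i) *If $H\in L^1\ell^1$ is supported in $t\geq0$, then $|\mathcal F(\mathcal E^TH)|+|\mathcal F(\psi_T\mathcal EH)|\lesssim[H]\,\mathcal M_1$.*

(ii) $|\xi|\,(\mathcal M_{6/5}*\mathcal M_{6/5})\lesssim L^4\mathcal W$.

(iii) *For $S\le2T$, $\|\mathcal F(\mathcal E^TF_S)\|_{L^2_\xi L^1_\tau}\lesssim YLS^{-11/p}$.*

*Statements (i) and (iii) also hold for each $\mathcal E_c$.*

**Proof.** (i) The Fourier transform of the truncated kernel of $\mathcal E_c$ is $O((|\tau-\omega_c|+1/T)^{-1})$. On $\mathcal N_c$, use $\mathcal W\le w_c$. Off $\mathcal N_c$, use $\mathcal W\le|\xi|\Sigma^{-2/5}$ and $|\xi|/|\tau-\omega_c|\lesssim\langle\tau\rangle^{-1}$. Multiplication by $\psi_T$ preserves the bound, because $\mathcal M_1(\tau-\tau',\xi)\lesssim\langle T\tau'\rangle\mathcal M_1(\tau,\xi)$.

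(ii) For two terms of the sum over $c$, the convolution in $\tau$ of the reciprocal denominators is at most

$$\frac{C\log(2+T|\Phi-\tau|)}{|\Phi-\tau|+1/T}\lesssim L\Big(1+\sum_\delta\delta^{-1}1_{|\Phi-\tau|\le\delta}\Big),$$

where $\delta\in[1/T,1]$ is dyadic. Apply Proposition 5.2. For the other pairs of terms, the convolution in $\tau$ is $O(L)$, and the Cauchy–Schwarz inequality in $\eta$ finishes the estimate.

(iii) For $|\tau|\le CT^3$, use (i) and Lemma 6.2. For larger $|\tau|$, the integrand is $O(|\tilde F_S|/|\tau|)$. That range contributes at most $CT^{-3/2}\|F_S\|_{L^2\ell^2}\lesssim\varepsilon/T$. ■

On $[T/2,2T]$ we have $u=\sum_{S\le2T}\mathcal EF_S$. Lemma 5.1 and (4.2) give, on this interval,

$$\|\mathcal EF_S(t)\|_{\ell^\infty}\lesssim\varepsilon(S/T)^{1+\sigma}.\tag{6.1}$$

Use (6.1) for $S\le T^{1/2}$, and Lemma 6.3(iii) for the other $S$. The result is

$$\|u(t)\|_{\ell^\infty}\lesssim YT^{-5/p}.\tag{6.2}$$

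The next lemma is the main nonlinear estimate.

**Lemma 6.4.** *For any two entries $u',u''$ of $u$,*

$$\big\||D|(\psi_Tu'u'')\big\|_{(p)}\lesssim Y^2T^{-20/p-\sigma/(3p)}.$$

**Proof.** We suppress matrix indices. Call $S$ *early* if $S\le T^{1-\beta}/4$, and *late* otherwise.

*Step 1: one factor is late.* Let $U=\mathcal E^TF_{S'}$ with $S'$ late, and let $V=\psi_T\mathcal EF_S$, where $S,S'\le2T$.

Split each term of $\mathcal M_1$ according to whether its numerator exceeds $T^{\sigma/2}$. By Lemma 6.3(i), this gives $\tilde U=[F_{S'}](\mathcal U'+\mathcal U'')$ with

$$|\mathcal U'|\lesssim\mathcal M_1,\qquad\sup_\xi\|\mathcal U'(\cdot,\xi)\|_{L^2_\tau}\lesssim T^{(1+\sigma)/2},\qquad|\mathcal U''|\lesssim T^{-\sigma/10}\mathcal M_{6/5}.$$

By Lemmas 6.2 and 6.3, $\mathcal U''$ contributes $O(Y^2L^4T^{-\sigma/10})$.

For $\mathcal U'$, consider the sublinear operator

$$\mathcal Ag=\big[\,|D|(V\,\mathcal F^{-1}(g\,\mathcal U'))\big],\qquad g=g(\xi).$$

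Lemmas 6.2 and 6.3 give

$$\|\mathcal Ag\|_\infty\lesssim YL^4S^{-11/p}\|g\|_\infty .$$

On the other hand, (4.5) and (6.1) give

$$\|\mathcal Ag\|_2\lesssim\|V\|_{L^2\ell^\infty}\|g\,\mathcal U'\|_{L^2_{\tau,\xi}}\lesssim YS^2T^{-\sigma/2}\|g\|_2 .$$

Interpolate these bounds. The resulting power of $S$ is $\frac4p-\frac{11}p(1-\frac2p)<0$, so

$$\|\mathcal Ag\|_p\lesssim YL^4T^{-\sigma/p}\|g\|_p .$$

Take $g=[F_{S'}]$, for which $\|g\|_p\lesssim YT^{-20(1-\beta)/p}$. Recall that $20\beta=\sigma/2$. After summation over $S$ and $S'$, all products with a late factor contribute $O(Y^2L^6T^{-20/p-\sigma/(2p)})$.

*Step 2: both factors are early.* Let $H$ be the sum of the early $F_S$. Put $N=\Lambda T^{1-\beta}$ and $H^\flat=1_{|x|\le N}H$. By Lemma 6.2, (4.2) and (4.5),

$$\|H\|_{(\infty)}\lesssim Y,\qquad\|H-H^\flat\|_{(\infty)}\lesssim\varepsilon T^{-1/3}.$$

Lemma 6.3 allows us to replace $H$ by $H^\flat$, with error $O(Y^2L^4T^{-1/3})$.

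For $t\geq T/2$ we have $\mathcal EH^\flat=\sum_ce^{it\omega_c}f_c$, where $\hat f_c=m_c\tilde H^\flat(\omega_c(\xi),\xi)$. In particular,

$$|\hat f_c|\lesssim Yw_c,\qquad|\nabla^n\hat f_c|\lesssim\varepsilon T(N/|\xi|)^n .$$

It remains to estimate

$$|\xi|\iint\psi_T(t)e^{it(\Phi-\tau)}\hat f_a(\eta)\hat f_b(\eta')\,d\eta\,dt.\tag{6.3}$$

Let $\gamma=T^{-\beta/4}$. Choose a cutoff $\Theta(\eta)$ that equals $1$ outside $B_\gamma$, vanishes on $B_{\gamma/2}$, and satisfies $|\nabla^n\Theta|\lesssim\gamma^{-2n}$.

In the part of (6.3) containing $\Theta$, each integration by parts in $\eta$ gains

$$T^{-1}(N\gamma^{-2}+\gamma^{-3})\lesssim T^{-\beta/2}.$$

This part is therefore $O(\varepsilon^2/T)$.

In the part containing $1-\Theta$, integrate first in $t$. We have

$$T|\hat\psi(T(\tau-\Phi))|\lesssim T^{-1}+\sum_\delta\delta^{-1}1_{|\Phi-\tau|\le\delta},$$

with dyadic $\delta\in[1/T,\gamma]$. Proposition 5.2 and the Cauchy–Schwarz inequality bound this part by $CY^2L^3T^{-\beta\theta/8}\mathcal W$. This is sufficient, by the choice of $p$. ■

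**Proof of Proposition 6.1.** For $T\le4$, use (4.2) and (4.5). For $T\geq8$, either $F_T=0$, or $T\le4R$ and $F_T=-D^*(\psi_TG(u))$ with $\psi(t)=\chi(t)\phi(Tt/R)$. These functions $\psi$ form a bounded set.

Write $G$ as a polynomial with terms of degrees $2,\dots,p-1$, plus a remainder $O(|u|^p)$. By Lemma 4.1 and (6.2), $\psi_T$ times the remainder has $L^1\ell^1$ norm $O(\varepsilon^2/T)$. The quadratic terms are covered by Lemma 6.4.

A monomial of higher degree, multiplied by $\psi_T$, is $h=\psi_Tu'u''$ times entries of $\sum_{S\le2T}\mathcal E^TF_S$. Since $\Sigma^{-2/5}\in L^{12/5}$ and $p\geq12$,

$$\|\tilde h\|_{L^2_\xi L^\infty_\tau}\lesssim\big\||D|h\big\|_{(p)}.$$

By Lemma 6.3(iii), convolution with the transform of each further factor maps $L^2_\xi L^\infty_\tau$ into $L^\infty_{\tau,\xi}$ with norm $O(YL)$. Also $L^\infty_{\tau,\xi}\subset L^2_\xi L^\infty_\tau$. The factor $T^{-\sigma/(3p)}$ in Lemma 6.4 absorbs the boundedly many logarithms. Hence $\|F_T\|_{(p)}\lesssim Y^2T^{-20/p}$. ■

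**Proof of Theorem 3.1.** For bounded $R$, only finitely many $F_T$ are nonzero, and they depend continuously on $R$ in $L^1\ell^1$. So $X$ is finite and continuous in $R$. For $R=1$ we have $X\lesssim\varepsilon$. Proposition 6.1 now gives $X\lesssim\varepsilon$ for all $R$, provided $\varepsilon_0$ is small.

For $R\geq2T$, the block $F_T$ is the one belonging to (1.1). Thus the preceding estimates hold for (1.1) with $Y\lesssim\varepsilon$. Bounded times are covered by Lemma 4.1. Statement (i) follows from (6.2), whose proof applies also to $\partial_tq$ by (4.3).

For (ii), put $\hat f_c^+(\xi)=\sum_S\tilde F_S(\omega_c(\xi),\xi)$. By Lemma 6.2, the term with index $S$ has $L^2$ norm $O(\varepsilon S^{-11/p})$. For $t\in[T,2T]$, the blocks with $S\le T/2$ cancel in $\mathcal E_cF(t)-e^{it\omega_c}f_c^+$. Lemma 6.3(iii) controls $\mathcal E_cF_S(t)$ for $S=T,2T$. Therefore

$$\|\mathcal E_cF(t)-e^{it\omega_c}f_c^+\|_{\ell^2}\lesssim\varepsilon T^{-11/p}\log T .$$

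Replacing $\mathcal E_cF$ by $e^{it\omega_c}f_c^+$ in (4.3) defines the harmonic solution $q_+$. Both statements hold with $\alpha=5/p$. ■

## Appendix: Proof of Lemma 4.2

Suppose that $\xi,\eta,\eta'\neq0$, that $\nabla\Phi=0$, and, after relabelling coordinates, that $z_1=z_2=0$. Then $r_1=r_2=|s'/s|$.

In case (B) all the $r_j$ coincide. In case (A) they are either all distinct or all equal to $1$. Hence $r_3=r_1$ and

$$\omega_a(\eta')^2=r_1\omega_a(\eta)^2.\tag{A.1}$$

The equations $z_1=z_2=\partial_3\Phi=0$ leave two possibilities.

- **Type I:** $ss'>0$, $\xi_1=\xi_2=\pi$, and either $\xi=\boldsymbol\pi$ or $\eta_3'=\eta_3$.
- **Type II:** $ss'<0$, $\xi_1=\xi_2=0$, and $\eta'_3=\eta_3+\pi$.

In particular $\xi\in Z$. In both types $|\eta|^2+|\eta'|^2\geq4$, so (A.1) keeps $\eta$ and $\eta'$ away from zero. In type II,

$$(r_1-1)\omega_a(\eta)^2=4K_{a3}\cos\eta_3,\qquad|\xi|=2|\cos\eta_3| .$$

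Thus $r_1\neq1$ and $|\xi|\gtrsim1$. The set of these configurations is therefore compact, and so is $\mathcal S^c_{ab}$.

By compactness it suffices to prove the remaining assertions for $\delta_0=0$, that is, when $\Phi=\omega_c(\xi)$. Put

$$y=4-2\cos\eta_1-2\cos\eta_2,\qquad h=2-2\cos\eta_3 .$$

**Case (A).** Here $r_1=1$, so only type I occurs, and $s=s'$. Put $M=4(K_\parallel+2K_\perp)$, the maximum of each $\omega_c^2$.

If $\xi=\boldsymbol\pi$, then $\Phi^2=2(s^2+s'^2)=2M$, which is impossible. Otherwise

$$\Phi^2=8(K_{a1}+K_{a2})+4K_{a3}h,\qquad\omega_c(\xi)^2=4(K_{c1}+K_{c2})+K_{c3}h(4-h).$$

Since $8(K_\parallel+K_\perp)>M$, the branch $a$ must be the third. The branch $c$ cannot be the third as well, because then $\omega_c(\xi)^2<\Phi^2$.

It follows that $\omega_c^2\geq4(K_\parallel+K_\perp)$ on $Z_c$, for every $c$. On the other hand,

$$\omega_a(\eta)^2=\Phi^2/4\le M/4<4(K_\parallel+K_\perp).$$

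So $\eta\notin Z_a$.

**Case (B).** Let $v_a\in\{v_1,v_2\}$ be the speed of branch $a$, and let $r=v_1^2/v_2^2$. By assumption $r>1$ and $r\neq2$. Equation (A.1) reads $|\eta|/|\eta'|=v_a/v_b$. Note that $\eta\in Z$ requires $y\in\{0,8\}$ or $h\in\{0,4\}$.

In type II we have $|\eta|^2=y+h$, $|\eta'|^2=y+4-h$ and $|\xi|=|h-2|$. Also $\Phi^2=(v_a^2-v_b^2)(2h-4)$. Solving $\Phi^2=v_c^2|\xi|^2$ together with (A.1) gives

$$h-2=\frac{2(v_a^2-v_b^2)}{v_c^2},\qquad y=\frac{2(v_a^2+v_b^2)}{v_c^2}-2 .$$

If $v_c=v_1$, then $y=2/r$ and $|h-2|=2-2/r$. If $v_c=v_2$, then $y=2r$ and $|h-2|=2r-2$, which forces $r<2$. In neither case is $\eta\in Z$.

In type I we have $\Phi^2=(v_a^2+v_b^2)(|\eta|^2+|\eta'|^2)$. If $\xi=\boldsymbol\pi$, then $v_c^2=v_a^2+v_b^2$, that is, $r=2$, which is excluded. Otherwise $|\eta|^2=y+h$, $|\eta'|^2=8-y+h$, and

$$\frac{v_c^2}{v_a^2+v_b^2}=\varphi(h):=\frac{8+2h}{8+4h-h^2}.$$

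On $[0,4]$, the function $\varphi$ decreases from $1$ to a minimum greater than $0.9$ at $h_*=2\sqrt6-4$, and then increases to $2$. Hence $v_c=v_1$, and $v_a,v_b$ are not both equal to $v_1$. Together with the analysis of type II, this shows that $Z_c$ is empty on the slow branch when $r>2$. Two subcases remain.

*Subcase $v_a=v_b=v_2$.* Here $y=4$ and $r=2\varphi(h)\le4$. If $\eta\in Z$, then $h\in\{0,4\}$, and so $r=4$. But then $Z_a$ is empty.

*Subcase $v_a\neq v_b$.* Here $\varphi(h)=r/(r+1)<1$, so $h\notin\{0,4\}$. Suppose that $\eta\in Z_a$. Then $y\in\{0,8\}$ and $r=(8+h)/h$. Substitution gives $h^2+8h-8=0$. Thus $h=h_*$ and $r=5+2\sqrt6>4$.

Since $Z_a$ is nonempty, $a$ is the fast branch, and $\eta=(\pi,\pi,\eta_3)$. For this $r$, a point of $Z_a$ of that form can only come from the present subcase with $h=h_*$. Its third coordinate then satisfies $2-2\cos\eta_3=h_*(4-h_*)$. This contradicts $2-2\cos\eta_3=h_*$. Hence $\eta\notin Z_a$. ■
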